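# Sharp Limits of Debiased Inference in Partially Linear Quantile Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** A coefficient in a mean regression can be estimated at the parametric rate once the nuisance regression is learnable faster than $n^{-1/4}$, and no rate is needed if the treatment mechanism is known. We show that both guarantees fail for quantile regression, and we determine what replaces them. Suppose the nuisance function lies in a class of critical radius $\delta$, and the conditional density of the response is $\gamma$-Hölder in the response but arbitrary in the covariates. We prove that the minimax rate over such classes is
$$n^{-1/2}+\delta^{1+\kappa},\qquad \kappa=\min\{\gamma,\,2\gamma/(2\gamma+1)\}.$$
The lower bound already holds for sparse linear regression in a randomised experiment with known design. For Lipschitz densities, the sharp threshold for $\sqrt n$-consistency in an $s$-sparse, $d$-dimensional quantile regression is therefore $s\log d\asymp n^{2/5}$. The upper bound is attained by a new estimator whose instruments are chosen sequentially by a betting strategy. Below the threshold it gives uniformly valid Wald intervals with no model for the conditional density, and it is semiparametrically efficient given merely consistent working models. For $\beta$-Hölder nuisance functions and Lipschitz densities, we show that the threshold is $\beta=d/2$, whether or not the design is known.

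## 1 Introduction

Debiased machine learning (Chernozhukov et al., 2018) is usually justified by a rule of thumb: a low-dimensional parameter can be estimated at the parametric rate when the nuisance functions are learnt faster than $n^{-1/4}$. For the regression of a mean, the rule can be relaxed in two ways. If the outcome regression lies in a class that is learnable at this rate, almost nothing need be assumed about the treatment mechanism. If instead the conditional mean of the treatment is known, no rate is needed for the outcome regression.

Young and Shah (2024) develop the second route into a theory of robust semiparametric efficient (ROSE) estimation, in which the user declares certain conditional moments of the treatment to be estimable. They ask whether the theory extends to quantile regression, and whether regularisation bias can be diagnosed from the data. We study both questions by finding the best accuracy that any estimator can achieve in the quantile model.

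### 1.1 Motivation: the partially linear quantile model

Suppose that the $\tau$th conditional quantile of $Y$ given $(X,Z)$ is
$$q_P(X,Z)=\theta_PX+f_P(Z),$$
and write $p_P(X,Z)$ for the conditional density of $Y$ at this quantile. Given an instrument $a$ and an estimate $\tilde f$, we have to first order
$$\mathbb E\big[a(X,Z)\{\tau-\mathbb 1(Y\le\theta_PX+\tilde f(Z))\}\big]\approx\mathbb E\big[a(X,Z)\,p_P(X,Z)\,(f_P-\tilde f)(Z)\big].\tag{1}$$
In the mean model the factor $p_P$ is absent, so $a=X-\mathbb E[X\mid Z]$ removes the bias. Here the instrument must be orthogonal to the nuisance error in an inner product weighted by $p_P$, and randomising $X$ reveals nothing about this weight.

A heuristic suggests what the unknown weight costs. Let $f_P$ be learnable at rate $\delta$. Replacing $p_P$ in (1) by a kernel proxy of bandwidth $h$ introduces an error $\delta h^\gamma$. The proxy has variance $1/h$, so orthogonality to all plausible nuisance errors can only be enforced up to $\delta^2/\sqrt h$. Finally, (1) itself is accurate up to $\delta^{1+\min(\gamma,1)}$. Optimising over $h$ gives $\delta^{1+\kappa}$, where
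$$\kappa:=\min\Big\{\gamma,\frac{2\gamma}{2\gamma+1}\Big\}<1.\tag{2}$$
It is not evident that this rate can be attained when $p_P$ has no structure in $(X,Z)$, or that another method could not beat it.

### 1.2 Our contributions and organisation of the paper

We address three questions.

1. Does knowledge of the treatment mechanism give robustness, as it does for the mean?
2. What accuracy is possible when only $f_P$ is modelled?
3. When $\sqrt n$-consistency is possible, can it be had together with efficiency?

Section 2 answers the first question negatively. No estimator improves on $n^{-1/2}+\delta^{1+\kappa}$, even when $X$ is a fair coin independent of $Z$ and the law of $Z$ is known. For $\gamma\ge1/2$ the bias also cannot be diagnosed: honest confidence intervals must be this long even when $Y$ is in fact independent of $(X,Z)$.

Section 3 answers the other two. We construct an estimator attaining this rate for any nuisance class of critical radius $\delta$. Its instruments are orthogonal to the nuisance error in the unknown inner product, although that inner product is never estimated. The resulting thresholds are as follows.

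| Density smoothness | Minimax rate | Threshold for $\delta$ | Threshold for $s\log d$ |
|---|---|---|---|
| $\gamma=1/2$ | $n^{-1/2}+\delta^{3/2}$ | $n^{-1/3}$ | $n^{1/3}$ |
| $\gamma=1$ | $n^{-1/2}+\delta^{5/3}$ | $n^{-3/10}$ | $n^{2/5}$ |
| $\gamma=2$ | $n^{-1/2}+\delta^{9/5}$ | $n^{-5/18}$ | $n^{4/9}$ |
| Mean regression, unknown design | $n^{-1/2}+\delta^{2}$ | $n^{-1/4}$ | $n^{1/2}$ |

These rates are sharp for sparse regression, and hence for the worst class of a given complexity. Particular classes can be easier, and Section 4 finds the threshold for Hölder classes. All proofs are in the appendices.

### 1.3 Related literature

For sparse mean regression, Cai and Guo (2017) established the rate $n^{-1/2}+s\log d/n$ and showed that knowing the design removes the second term. Balancing weights achieve this rate without modelling the treatment (Javanmard and Montanari, 2014; Athey et al., 2018), and extend to general classes (Hirshberg and Wager, 2021). Gu et al. (2026), Gu (2026) and Hu and Simchi-Levi (2026) give sharp rates for the partially linear mean model with black-box classes. We follow Gu (2026) in pairing an upper bound for arbitrary classes with a lower bound for a sparse one. In the mean model the weight in (1) is known, so the difficulty studied here does not arise.

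Structure-agnostic lower bounds (Balakrishnan et al., 2023; Jin and Syrgkanis, 2025) take the errors of the nuisance estimates as given. Our lower bound concerns a fixed model and allows the statistician to estimate the nuisance functions in any way.

Partially linear quantile regression was studied by He and Shi (1996) and by Lee (2003), who gives the efficiency bound. Methods for high-dimensional inference include those of Zhao et al. (2014), Belloni et al. (2019), Giessing and Wang (2023) and Yan et al. (2023). These impose structure on the conditional density or on a density-weighted projection. We are not aware of an earlier lower bound that separates quantile from mean regression, or of a matching estimator.

Our mixtures follow the pattern of Cai and Guo (2017) and Robins et al. (2009), and our kernel proxy is that of Powell (1991). The sequential construction adapts approachability and defensive forecasting (Blackwell, 1956; Vovk et al., 2005; Gupta et al., 2022), with the multiplicative update of Cesa-Bianchi et al. (2007). Deshpande et al. (2018) used predictable weights to debias least squares under adaptive sampling.

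### 1.4 Notation

We observe $2n$ i.i.d. copies of $(Y,X,Z)$, split into a main sample, indexed by $t=1,\dots,n$, and an auxiliary sample. Let $\operatorname{clip}(u)=\max\{-1,\min(1,u)\}$ and $\operatorname{sgn}(0)=1$. The norm $\|\cdot\|_r$ of a function is that of $L_r(P)$, with any estimated function held fixed.

If $\ell$ is the largest integer below $\gamma$, the $\gamma$-Hölder norm of a function is the largest supremum norm of its derivatives of order $0,\dots,\ell$, plus the largest $(\gamma-\ell)$-Hölder constant of those of order $\ell$. The symbols $O_{\mathcal P}$ and $o_{\mathcal P}$ denote orders in probability, uniformly over $P\in\mathcal P$. Function classes may depend on $n$, but the constants $C,c>0$ do not.

## 2 Limits of robust estimation

### 2.1 The model

Fix $\tau\in(0,1)$, $\gamma>0$, $L\ge1$, $0<\underline p\le\min(\tau,1-\tau)/8$ and $0<\underline v\le1/2$. Let $\mathcal F$ be a class of measurable functions from the covariate space $\mathcal Z$ to $[-1,1]$.

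**Assumption 1 (Model assumptions).** The class $\mathcal P(\mathcal F)$ consists of the laws satisfying the following.

- **(M1)** (*Overlap*) $|X|\le1$ and $\mathbb E\operatorname{Var}(X\mid Z)\ge\underline v$.
- **(M2)** (*Quantile restriction*) $\mathbb P(Y\le q_P(X,Z)\mid X,Z)=\tau$, where $q_P=\theta_PX+f_P(Z)$, $|\theta_P|\le1$ and $f_P\in\mathcal F$.
- **(M3)** (*Conditional density*) On $[-3,3]$, the law of $Y$ given $(X,Z)=(x,z)$ has a density $p(\cdot\mid x,z)\ge\underline p$ with $\gamma$-Hölder norm at most $L$.

The density may depend on $(x,z)$ in any measurable way, and $Y$ need have no moments. Our leading example is the sparse class
$$\mathcal F_{s,d}=\{z\mapsto z^\top b:\ \|b\|_0\le s,\ \|b\|_1\le1\},\qquad\mathcal Z=[-1,1]^d.$$

### 2.2 Slow rates for estimating the target

**Theorem 1 (Lower bound under a known design).** *Let $d\ge2$, $1\le s\le d^{1/3}$ and $s^2\log d\le n$. Put $\delta=(s\log d/n)^{1/2}$ and $r_n=n^{-1/2}+\delta^{1+\kappa}$. Let $\mathcal P$ be the set of laws in $\mathcal P(\mathcal F_{s,d})$ under which $X$ and the coordinates of $Z$ are independent uniform signs. For every $\alpha\in(0,1/3)$ there is $c>0$, depending only on $(\alpha,\gamma,\tau)$, such that the following hold.*

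*(a) Every estimator satisfies $\sup_{P\in\mathcal P}\mathbb P_P(|\hat\theta-\theta_P|\ge cr_n)\ge(1-\alpha)/2$.*

*(b) There is $P_0\in\mathcal P$ under which every interval with coverage at least $1-\alpha$ throughout $\mathcal P$ has length at least $cr_n$, with probability at least $1-3\alpha$. If $\gamma\ge1/2$, we may take $P_0$ such that $Y$ is independent of $(X,Z)$ and has constant density on $[-3,3]$.*

Every conditional moment of $X$ given $Z$ is known in Theorem 1, so no choice of estimable moments yields a quantile analogue of the ROSE guarantee. In the least favourable laws, the whole conditional distribution of $Y$ depends on $Z$ only through the sparse index that defines $f_P$. Assuming that the density is also sparse in this sense therefore does not help.

## 3 Estimation by predictable balancing

### 3.1 The estimator

From the auxiliary sample we take a pilot $\tilde q=\tilde\theta X+\tilde f(Z)$, with $|\tilde\theta|\le1$ and $|\tilde f|\le1$. Let $K$ be a bounded kernel supported on $[-1,1]$, with integral one and vanishing moments of orders $1,\dots,\ell$. Define
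$$R_t=\tau-\mathbb 1\{Y_t\le\tilde q(X_t,Z_t)\},\qquad K_t=\frac1hK\Big(\frac{Y_t-\tilde q(X_t,Z_t)}h\Big).$$
We want instruments $a_t$ that make $\sum_ta_tK_t(f_P-\tilde f)(Z_t)$ small and $\sum_ta_tK_tX_t$ large. Choosing them jointly, as in the mean model, would make $a_t$ depend on $Y_t$ and so bias $\sum_ta_tR_t$. We therefore choose $a_t$ before reading $Y_t$.

A *dictionary* is a finite indexed family $\mathcal V$ of functions $v:\mathcal Z\to[-1,1]$, which may depend on the auxiliary sample. Each has a mass $\pi_v>0$ and a rate $\eta_v\in(0,\bar\eta]$, where $\sum_v\pi_v\le1$ and $\bar\eta=h/(2\|K\|_\infty)$. With each $v$ the dictionary contains $-v$, with the same mass and rate.

Think of each $v$ as a gambler who profits from imbalance in the direction $v$. One further gambler, labelled $*$, profits if the instruments lose their correlation with $X$. The instrument is chosen so that the gamblers' total wealth cannot grow in expectation.

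> **Algorithm 1: Predictable balancing.**
>
> **Input:** main sample, pilot, kernel, bandwidth and dictionary; optionally, a working weight $w(x,z)\in[\underline w,1/2]$ computed from the auxiliary sample, with $\underline w>0$ fixed.
>
> Set $W_{v,0}=\pi_v$, $W_{*,0}=1$ and $\eta_*=\bar\eta/\sqrt{nh}$. For $t=1,\dots,n$:
>
> 1. Put $g_t=\sum_v\eta_vW_{v,t-1}\,v\big/(\eta_*W_{*,t-1})$ and $\bar g_t=\operatorname{clip}(g_t)$.
> 2. Use either the *sign instrument* $a_t=\operatorname{sgn}\{X_t-g_t(Z_t)\}$ or the *weighted instrument* $a_t=w(X_t,Z_t)\{X_t-\bar g_t(Z_t)\}$, making the same choice for all $t$.
> 3. Update $W_{v,t}=W_{v,t-1}\{1+\eta_va_tK_tv(Z_t)\}$ and $W_{*,t}=W_{*,t-1}\{1-\eta_*a_tK_t\bar g_t(Z_t)\}$.
>
> **Output:** $\hat I=n^{-1}\sum_ta_tK_tX_t$ and $\hat\theta=\tilde\theta+(n\hat I)^{-1}\sum_ta_tR_t$.

The construction needs only the positivity of $p_P$, and not its values.

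### 3.2 Asymptotic properties

The imbalance in a direction $\Delta$ is governed by
$$\operatorname{cost}(\Delta)=\min\bigg\{\sum_vb_v\Big(\frac{\log(e/\pi_v)}{n\eta_v}+\frac{\eta_v\|v\|_2^2}h\Big)+\|r\|_1:\ \Delta=\sum_vb_vv+r,\ b_v\ge0\bigg\}.$$
Throughout this section, $\mathcal P\subseteq\mathcal P(\mathcal F)$ and $\delta=\delta_n\to0$ with $n\delta^2\ge\log n$. We take $h=\delta^{\kappa/\gamma}$, so that $h\ge\delta$ and $\delta^2/\sqrt h\le\delta h^\gamma=\delta^{1+\kappa}$.

**Assumption 2 (Quality of the pilot and dictionary).**

- **(D1)** $\|\tilde q-q_P\|_2=O_{\mathcal P}(\delta)$.
- **(D2)** $\operatorname{cost}(f_P-\tilde f)=O_{\mathcal P}(\delta^2/\sqrt h)$.

**Theorem 2 (Upper bound and uniform asymptotic Gaussianity).** *Under Assumptions 1 and 2, with either instrument, $\hat I\ge c-o_{\mathcal P}(1)$ and*
$$\hat\theta-\theta_P=O_{\mathcal P}\big(n^{-1/2}+\delta^{1+\kappa}\big).$$
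*If $\delta^{1+\kappa}=o(n^{-1/2})$ and the sign instrument is used, then*
$$\sup_{P\in\mathcal P}\sup_{x\in\mathbb R}\bigg|\mathbb P_P\bigg(\frac{\sqrt n\,\hat I\,(\hat\theta-\theta_P)}{\sqrt{\tau(1-\tau)}}\le x\bigg)-\Phi(x)\bigg|\to0,\tag{3}$$
*where $\Phi$ is the standard Gaussian distribution function.*

Assumption 2 can be met under the usual entropy condition for estimating $f_P$. Let $H(u)$ be the logarithm of the smallest number of supremum-norm balls of radius $u$, centred in $\mathcal F$, that cover $\mathcal F$. We say that $\mathcal F$ has *critical radius* $\delta$ if
$$\int_0^\delta\sqrt{H(u)}\,du=O(\sqrt n\,\delta^2).\tag{4}$$

**Proposition 3 (Construction of the pilot and dictionary).**

*(a) If (4) holds, there is a pilot satisfying (D1). Moreover, for any pilot satisfying (D1), there is a dictionary satisfying (D2). Both can be constructed without knowledge of $P$.*

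*(b) Let $\mathcal F=\mathcal F_{s,d}$, $d\ge2$ and $\delta^2\ge s\log d/n$. If the pilot is linear in $z$, with coefficient error $O_{\mathcal P}(\sqrt s\,\delta)$ in $\ell_1$, then (D2) holds for the dictionary of signed coordinate functions, with $\pi_v=1/(2d)$ and $\eta_v=\bar\eta\{\log d/(nh)\}^{1/2}$.*

In case (b), Algorithm 1 takes $O(nd)$ operations. The required pilot rates are those of $\ell_1$-penalised quantile regression under standard design conditions (Belloni and Chernozhukov, 2011).

**Corollary 4 (Minimax rate in sparse quantile regression).** *Suppose $d\ge n^{a}$ for a fixed $a>0$, $s\le d^{1/3}$, $s^2\log d\le n$ and $s\log d=o(n)$. The minimax rate, in probability, for estimating $\theta_P$ over $\mathcal P(\mathcal F_{s,d})$ is*
$$n^{-1/2}+\Big(\frac{s\log d}n\Big)^{(1+\kappa)/2}.$$
*It is unchanged if the design is known to be that of Theorem 1. In particular, uniformly $\sqrt n$-consistent estimators exist if and only if $s\log d=O(n^{\kappa/(1+\kappa)})$.*

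Taking $s=1$ and $\log d\asymp n\delta^2$ shows that, for every admissible sequence $\delta$, the rate in Theorem 2 cannot be improved over the classes satisfying (4).

### 3.3 Efficient weights

With the weighted instrument, Algorithm 1 recovers the orthogonal score for its working weight.

**Theorem 5 (Efficiency without auxiliary rates).** *Let Assumptions 1 and 2 hold with $\delta^{1+\kappa}=o(n^{-1/2})$, and use the weighted instrument. Suppose $\|w-w_P\|_2=o_{\mathcal P}(1)$ for some $w_P$ with values in $[\underline w,1/2]$. Put*
$$m_P(Z)=\frac{\mathbb E[w_Pp_PX\mid Z]}{\mathbb E[w_Pp_P\mid Z]},\qquad I_P=\mathbb E[w_Pp_P(X-m_P)^2],$$
*and suppose $\operatorname{cost}(m_P)=o_{\mathcal P}(1)$. Then $\hat I=I_P+o_{\mathcal P}(1)$ and*
$$\hat\theta-\theta_P=\frac1{nI_P}\sum_{t=1}^nw_P(X_t,Z_t)\{X_t-m_P(Z_t)\}\big[\tau-\mathbb 1\{Y_t\le q_P(X_t,Z_t)\}\big]+o_{\mathcal P}(n^{-1/2}).$$

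The condition on $m_P$ requires no rate. Given any $L_1$-consistent estimate $\tilde m$ with values in $[-1,1]$, halve the existing masses and add $\pm\tilde m$ to the dictionary, each with mass $1/4$ and rate $\eta_*$. Then $\operatorname{cost}(m_P)\le C(nh)^{-1/2}+\|\tilde m-m_P\|_1$.

The asymptotic variance is the sandwich $\tau(1-\tau)\mathbb E[w_P^2(X-m_P)^2]/I_P^2$. For $w_P\propto p_P$ it equals
$$\tau(1-\tau)\Big/\inf_g\mathbb E\big[p_P^2\{X-g(Z)\}^2\big],$$
which is the semiparametric efficiency bound of the partially linear quantile model (Lee, 2003). Exchanging the two samples and averaging gives the same expansion over all $2n$ observations.

## 4 Smooth nuisance functions

For a $\beta$-Hölder ball on $[0,1]^d$ and $\gamma=1$, Theorem 2 gives $\sqrt n$-consistency when $\beta>3d/4$. The local structure of this class permits more: each resolution level can be balanced more tightly, using its own bandwidth.

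**Theorem 6 (The threshold for Hölder classes).** *Let $\gamma\ge1$, let $d$ and $C_Z\ge1$ be fixed, and let $\mathcal F$ be the unit $\beta$-Hölder ball on $[0,1]^d$. Let $\mathcal P$ consist of the laws in $\mathcal P(\mathcal F)$ under which $Z$ has a density between $1/C_Z$ and $C_Z$.*

*(a) If $\beta>d/2$, there are statistics $\hat\theta$ and $\hat I\ge c-o_{\mathcal P}(1)$ satisfying (3).*

*(b) If $\beta<d/2$, then for every $\alpha\in(0,1)$ there is $c>0$ such that every estimator satisfies*
$$\sup_{P\in\mathcal P}\mathbb P_P\big(|\hat\theta-\theta_P|\ge cn^{-2\beta/(2\beta+d)}\big)\ge(1-\alpha)/2.$$
*This remains true when the law of $(X,Z)$ is known.*

Part (a) requires no smoothness of the treatment mechanism, or of the conditional density as a function of the covariates. By part (b), knowing the treatment mechanism does not lower the threshold. In the mean model, such knowledge gives $\sqrt n$-consistency for every bounded $f_P$.

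## 5 Discussion

The robustness that randomisation provides in mean regression comes from a special feature of that model: the derivative of its moment condition with respect to the nuisance function is known. For quantiles this derivative is a conditional density. We have identified the exact cost of not knowing it, and shown that paying this cost requires no model for how the density varies with the covariates.

Several questions remain. Our bandwidth uses $\gamma$ and $\delta$. Theorem 1(b) limits the adaptivity of confidence intervals, but leaves open whether point estimators can adapt. For Hölder classes, we have not treated $\beta=d/2$ or $\gamma<1$, nor determined the exact rate below the threshold. It would also be interesting to apply predictable balancing to other models with an unknown positive Jacobian, such as censored regression.

## Appendix A: Proof of Theorem 1

We construct a law $P_0$ with $\theta_{P_0}=0$, and laws $P_S$ sharing a parameter $\theta_1$ with $|\theta_1|\ge2cr_n$. We show that the average of the $P_S^{\otimes2n}$ is within total variation distance $\alpha$ of $P_0^{\otimes2n}$. Part (a) then follows from Le Cam's two-point argument. Part (b) follows because, under $P_0$, an honest interval contains both $0$ and $\theta_1$ with probability at least $1-3\alpha$. It suffices to obtain each of the two terms of $r_n$ separately.

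Put $p_0=\min(\tau,1-\tau)/4$. Fix a distribution function $F_0$ with $F_0(y)=\tau+p_0y$ on $[-3,3]$, and two infinitely differentiable functions:

- $\chi$, supported on $[-3,3]$ and equal to one on $[-2,2]$;
- $J$, odd, supported on $[-1,1]$, non-negative on $[0,1]$, and with $J(t)=t$ on $[0,1/2]$.

For the term $n^{-1/2}$, compare the conditional distribution functions $F_0(y)$ and $F_0(y)-p_0\theta x\chi(y)$, where $\theta=c_0n^{-1/2}$. The second has $\tau$th quantile $\theta x$, and the $\chi^2$ divergence per observation is at most $C\theta^2$. Taking $c_0$ small gives the claim. We turn to the term $\delta^{1+\kappa}$.

**Step 1: Construction.** For $S\subset\{1,\dots,d\}$ of size $s$, let $U=U_S=s^{-1/2}\sum_{j\in S}Z^{(j)}$, where $Z^{(j)}$ is the $j$th coordinate of $Z$. Put
$$\lambda=c_0\delta,\qquad h=4\lambda^{\kappa/\gamma},\qquad\epsilon=c_1h^\gamma.$$
We first choose $c_1$ small in terms of $(\gamma,\tau)$, and then $c_0$ small in terms of $(\alpha,\gamma,\tau)$. We have $4\lambda\le h\le1$ and $|\lambda U|\le\lambda\sqrt s\le c_0$. Define
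$$\Omega(t,u)=\begin{cases}\operatorname{clip}(u)J(t),&\gamma\ge1/2,\\ J(t)^2,&\gamma<1/2,\end{cases}\qquad M(\theta)=\mathbb E\,\Omega\Big(\frac{\theta+\lambda U}h,U\Big).$$
In both cases $\Omega(-t,-u)=\Omega(t,u)$, $|\Omega(t,u)|\le C|t|$ and $|\partial_t\Omega|\le C$.

Since $\mathbb EU^2=1$ and $\mathbb EU^4\le3$, we have $\mathbb E[U^2\mathbb 1(|U|\le2)]\ge1/4$. The integrand in $M(0)$ is non-negative. On $\{|U|\le2\}$ it is at least $\lambda U^2/(4h)$; for $\gamma<1/2$ this uses $h=4\lambda$. Hence
$$\frac\lambda{16h}\le M(0)\le\frac{C\lambda}h.$$
The map $\theta\mapsto\epsilon hM(\theta)$ has Lipschitz constant $C\epsilon\le p_0/2$. The equation
$$p_0\theta+\epsilon hM(\theta)=0\tag{5}$$
therefore has a unique root $\theta_1$, and $\frac23\epsilon hM(0)\le p_0|\theta_1|\le2\epsilon hM(0)$. Thus $c\,\delta^{1+\kappa}\le|\theta_1|\le\lambda$.

Write $q(x,u)=\theta_1x+\lambda u$ and
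$$\xi(x,u)=-p_0\,q(x,u)-x\epsilon h\,\Omega\{q(x,u)/h,u\}.$$
Under $P_S$, let $Y$ have conditional distribution function
$$F(y\mid x,u)=F_0(y)+x\epsilon h\,\Omega(y/h,u)+\xi(x,u)\chi(y),\qquad u=U_S.$$
By (5) and the symmetries of $\Omega$ and $U$, we have $\mathbb E\xi(x,U)=0$ for $x=\pm1$. Under $P_0$, let $Z$ be independent of $(X,Y)$, and let $Y$ have conditional distribution function $\mathbb EF(y\mid x,U)$. This equals $F_0(y)$ if $\gamma\ge1/2$, and $F_0(y)+x\epsilon hJ(y/h)^2$ otherwise.

**Step 2: The laws belong to the model.** We have $|\xi|\le C|q|\le Cc_0$. The perturbation of the density, $x\epsilon\,\partial_t\Omega(y/h,u)+\xi\chi'(y)$, is supported on $[-3,3]$ and integrates to zero. Its Hölder norm is at most $C(c_1+c_0)\le p_0/2$. So these are probability distributions satisfying (M3).

By the definition of $\xi$, $F(q(x,u)\mid x,u)=\tau$. Hence $P_S$ has parameter $\theta_1$ and nuisance function $\lambda U_S\in\mathcal F_{s,d}$. Since $J(0)=0$, the law $P_0$ has parameter $0$ and nuisance function $0$.

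**Step 3: The mixture is close to $P_0$.** Write $dP_S/dP_0=1+\phi(Y,X,U_S)$. Then $\mathbb E\phi(y,x,U)=0$ for each $(y,x)$, and
$$\mathbb E_{P_0}\phi^2\le C\big\{\epsilon^2h\,\mathbb 1(\gamma\ge1/2)+\mathbb E\xi^2\big\}\le C\lambda^2.$$
Here we used that $h^{2\gamma+1}=C\lambda^2$ when $\gamma\ge1/2$, and that $\Omega$ does not depend on $u$ otherwise.

For fixed $(y,x)$, $\phi(y,x,U_S)$ is a centred symmetric function of the signs indexed by $S$. Its Walsh expansion is therefore $\sum_{k\ge1}\phi_k\sum_{I\subset S,|I|=k}\prod_{j\in I}Z^{(j)}$. If $|S\cap S'|=i$, then
$$0\le\mathbb E[\phi(y,x,U_S)\phi(y,x,U_{S'})]=\sum_{k\ge1}\phi_k^2\binom ik\le\frac is\sum_{k\ge1}\phi_k^2\binom sk=\frac is\,\mathbb E\phi(y,x,U)^2.$$
Let $S,S'$ be independent and uniform. One plus the $\chi^2$ divergence of the mixture from $P_0^{\otimes2n}$ is at most
$$\mathbb E\big(1+C\lambda^2|S\cap S'|/s\big)^{2n}\le\mathbb E\,d^{\,a|S\cap S'|},\qquad a=2Cc_0^2\le1/3.$$
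The moment generating function of a hypergeometric variable is bounded by that of the corresponding binomial (Hoeffding, 1963, Theorem 4). The last expectation is thus at most
$$\exp\{s^2(d^a-1)/d\}\le e^{3a},$$
using $s^2\le d^{2/3}$ and the convexity bound $d^a-1\le3a\,d^{1/3}$. For small $c_0$, the total variation distance is at most $\alpha$. ∎

## Appendix B: Proofs for Section 3

We condition on the auxiliary sample throughout, except in constructing the pilot. Write $\mathbb E_{t-1}$ for expectation given also the first $t-1$ main observations. Put
$$D=q_P-\tilde q,\quad\Delta=f_P-\tilde f,\quad\tilde p=p(\tilde q\mid X,Z),\quad\bar K=\mathbb E[K_t\mid X,Z],\quad R_t^0=\tau-\mathbb 1\{Y_t\le q_P(X_t,Z_t)\}.$$
Both $q_P$ and $\tilde q$ lie in $[-2,2]$, and $h\le1$. Taylor's theorem and (M3) give
$$|\bar K-\tilde p|\le Ch^\gamma,\qquad\mathbb E[|K_t|\mid X,Z]\le C,\qquad\mathbb E[K_t^2\mid X,Z]\le C/h,\tag{6}$$
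$$\big|\mathbb E[R_t\mid X,Z]-\tilde pD\big|\le L|D|^{1+\min(\gamma,1)},\qquad\mathbb E[(R_t-R_t^0)^2\mid X,Z]\le L|D|.\tag{7}$$
In particular, $\bar K\ge\underline p/2$ for large $n$. By (M1), $\underline v(\theta_P-\tilde\theta)^2\le\|D\|_2^2$, so (D1) implies $|\theta_P-\tilde\theta|+\|\Delta\|_2=O_{\mathcal P}(\delta)$.

### B.1 The balancing lemma

**Lemma 7.** *Let $\alpha\in(0,1)$, and let $G$ be an integrable function of $z$ determined by $P$ and the auxiliary sample. For large $n$, with probability at least $1-3\alpha$,*
$$\Big|\frac1n\sum_ta_tK_tG(Z_t)\Big|\le C_\alpha\operatorname{cost}(G)\qquad\text{and}\qquad\frac1n\sum_ta_tK_t\bar g_t(Z_t)\ge-\frac{C_\alpha}{\sqrt{nh}}.$$

*Proof.* Both instruments satisfy $|a_t|\le1$, so every update factor lies in $[1/2,3/2]$. Let $W_t=W_{*,t}+\sum_vW_{v,t}$. By the definition of $g_t$,
$$W_t-W_{t-1}=\eta_*W_{*,t-1}\,K_t\,a_t\{g_t(Z_t)-\bar g_t(Z_t)\}.$$
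If $g_t(Z_t)>1$ then $a_t\le0$, and if $g_t(Z_t)<-1$ then $a_t\ge0$. Hence $a_t(g_t-\bar g_t)(Z_t)\le0$ always. This factor does not involve $Y_t$, and $\bar K\ge0$, so $W_t$ is a positive supermartingale with $W_0\le2$. Thus $W_n\le2/\alpha$ with probability at least $1-\alpha$.

On this event, apply $\log(1+x)\ge x-x^2$, valid for $|x|\le1/2$, to each wealth. Using both $v$ and $-v$, we obtain for all $v\in\mathcal V$
$$\Big|\sum_ta_tK_tv(Z_t)\Big|\le\frac{\log\{2/(\alpha\pi_v)\}}{\eta_v}+\eta_v\sum_tK_t^2v(Z_t)^2,$$
and likewise
$$-\sum_ta_tK_t\bar g_t(Z_t)\le\frac{\log(2/\alpha)}{\eta_*}+\eta_*\sum_tK_t^2.$$

Take a representation $G=\sum_vb_vv+r$ attaining the cost. By (6), the variable
$$n^{-1}\sum_t\Big\{K_t^2\sum_vb_v\eta_vv(Z_t)^2+|K_tr(Z_t)|\Big\}$$
has mean at most $C\operatorname{cost}(G)$. Markov's inequality gives the first claim. The second follows from Markov's inequality for $\sum_tK_t^2$, because $\eta_*\asymp\sqrt{h/n}$. ∎

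### B.2 Proof of Theorem 2

Write
$$\hat I=\frac1n\sum_tK_ta_t\{X_t-\bar g_t(Z_t)\}+\frac1n\sum_ta_tK_t\bar g_t(Z_t).$$
For either instrument, $a_t(X_t-\bar g_t)\ge c(X_t-\bar g_t)^2$. Since $\bar g_t$ is a function of $z$ determined by the past, (M1) gives $\mathbb E_{t-1}[K_ta_t(X_t-\bar g_t)]\ge c\,\underline p\,\underline v/2$. By (6), the first average differs from the average of these conditional means by $O_{\mathcal P}\{(nh)^{-1/2}\}$. As $nh\to\infty$, Lemma 7 yields $\hat I\ge c-o_{\mathcal P}(1)$.

Let $\zeta_t=R_t-R_t^0-K_tD(X_t,Z_t)$. Since $D=(\theta_P-\tilde\theta)X+\Delta$, we have the identity
$$\hat I(\hat\theta-\theta_P)=\frac1n\sum_ta_tR_t^0+\frac1n\sum_ta_t\zeta_t+\frac1n\sum_ta_tK_t\Delta(Z_t).\tag{8}$$
By (6), (7), Jensen's inequality and $h\ge\delta$,
$$\big\|\mathbb E[\zeta_t\mid X,Z]\big\|_1\le C\big(h^\gamma\|D\|_2+\|D\|_2^{1+\min(\gamma,1)}\big)=O_{\mathcal P}(\delta^{1+\kappa}),$$
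$$\mathbb E\zeta_t^2\le C\big(\|D\|_2+\|D\|_2^2/h\big)=O_{\mathcal P}(\delta).$$
The instrument $a_t$ is bounded and is determined by the past and $(X_t,Z_t)$. The second term of (8) is therefore $O_{\mathcal P}(\delta^{1+\kappa}+\sqrt{\delta/n})$. The third is $O_{\mathcal P}(\delta^{1+\kappa})$ by Lemma 7 and (D2). Hence
$$\hat I(\hat\theta-\theta_P)=\frac1n\sum_ta_tR_t^0+O_{\mathcal P}(\delta^{1+\kappa})+o_{\mathcal P}(n^{-1/2}).\tag{9}$$

The $a_tR_t^0$ are bounded martingale differences, which gives the rate. For the sign instrument, their conditional variance is exactly $\tau(1-\tau)$. The martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1), applied along an arbitrary sequence of laws in $\mathcal P$, proves (3). ∎

### B.3 Proof of Proposition 3

**The pilot.** We use only $H(\delta)=O(n\delta^2)$, which follows from (4) by monotonicity of $H$. Let $\mathcal Q$ consist of the functions $\theta x+f(z)$, with $\theta$ in a $\delta$-grid of $[-1,1]$ and $f$ in a minimal $\delta$-net of $\mathcal F$. Then $\log|\mathcal Q|=O(n\delta^2)$, and some element of $\mathcal Q$ is within $2\delta$ of $q_P$.

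Let $\tilde q$ minimise over $\mathcal Q$ the empirical check loss $\varrho(u)=u\{\tau-\mathbb 1(u\le0)\}$ on the auxiliary sample. The excess loss $e_q=\varrho(Y-q)-\varrho(Y-q_P)$ satisfies $|e_q|\le|q-q_P|\le4$, and
$$\mathbb Ee_q=\mathbb E\int_{q_P}^q\{\mathbb P(Y\le y\mid X,Z)-\tau\}\,dy\in\Big[\tfrac{\underline p}2\|q-q_P\|_2^2,\ \tfrac L2\|q-q_P\|_2^2\Big].$$
By Bernstein's inequality and a union bound, with probability tending to one uniformly in $P$, every empirical mean of $e_q$ is within $\frac12\mathbb Ee_q+C\delta^2$ of $\mathbb Ee_q$. Comparing $\tilde q$ with the nearby element of $\mathcal Q$ gives (D1).

**The dictionary.** Put $u_l=2^{-l}\delta$ and $H_l=H(u_l)+l+1$, and let $\mathcal N_l$ be a minimal $u_l$-net. For large $n$ we have $H_0\le nh$. Let $l^*$ be the largest $l$ with $H_l\le nh$. The dictionary consists of:

- $\pm\operatorname{clip}\{(f_0-\tilde f)/\sqrt h\}$ for $f_0\in\mathcal N_0$, each with mass $e^{-H(\delta)}/4$ and rate $\bar\eta$;
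- for $1\le l\le l^*$, the functions $\pm(f_l-f_{l-1})/(3u_l)$, where $f_l\in\mathcal N_l$, $f_{l-1}\in\mathcal N_{l-1}$ and $\|f_l-f_{l-1}\|_\infty\le3u_l$, each with mass $e^{-2H_l}$ and rate $\bar\eta\sqrt{H_l/(nh)}$.

The masses sum to less than one. Choose $f_l\in\mathcal N_l$ within $u_l$ of $f_P$, and write
$$\Delta=(f_0-\tilde f)+\sum_{l=1}^{l^*}(f_l-f_{l-1})+(f_P-f_{l^*}).$$

The first term is $\sqrt h\,v+r$, with $v\in\mathcal V$, $\|v\|_2^2\le\|f_0-\tilde f\|_2^2/h$ and $|r|\le(f_0-\tilde f)^2/\sqrt h$. Since $\bar\eta\asymp h$ and $\|f_0-\tilde f\|_2=O_{\mathcal P}(\delta)$, its cost is $O_{\mathcal P}(\delta^2/\sqrt h)$.

The $l$th increment costs at most $Cu_l\sqrt{H_l/(nh)}$. The last term is bounded by $2u_{l^*+1}\le2u_{l^*+1}\sqrt{H_{l^*+1}/(nh)}$. Together they cost at most
$$\frac C{\sqrt{nh}}\sum_{l\ge1}u_l\sqrt{H_l}\le\frac C{\sqrt{nh}}\Big(\int_0^\delta\sqrt{H(u)}\,du+\delta\Big)=O(\delta^2/\sqrt h).$$
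This proves (a).

For (b), the rates are admissible because $h\ge\delta^2\ge\log d/n$. Expanding $\Delta$ in coordinates gives
$$\operatorname{cost}(\Delta)=O_{\mathcal P}\big(\sqrt s\,\delta\sqrt{\log d/(nh)}\big)=O_{\mathcal P}(\delta^2/\sqrt h).\qquad∎$$

### B.4 Proof of Corollary 4

Covering the unit $\ell_1$-ball on each support gives $H(u)\le s\log d+s\log(3/u)$ for $u\le1$. Since $d\ge n^a$, condition (4) and $n\delta^2\ge\log n$ both hold with $\delta=C(s\log d/n)^{1/2}$. Theorem 2 and Proposition 3(a) give the upper bound, and Theorem 1 gives the lower bound. ∎

### B.5 Proof of Theorem 5

Lemma 7, applied with $G=m_P$, gives
$$\frac1n\sum_ta_tK_t\{\bar g_t(Z_t)-m_P(Z_t)\}\ge-o_{\mathcal P}(1).$$
By (6), we may replace the summands by their conditional means at a cost of $o_{\mathcal P}(1)$. Also $\|w\bar K-w_Pp_P\|_1=o_{\mathcal P}(1)$, by (6), (M3) and (D1). All other factors are bounded, so uniformly in $t$,
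$$\begin{aligned}\mathbb E_{t-1}[a_tK_t(\bar g_t-m_P)]&=\mathbb E_{t-1}[w_Pp_P(X-\bar g_t)(\bar g_t-m_P)]+o_{\mathcal P}(1)\\&=-\mathbb E_{t-1}[w_Pp_P(\bar g_t-m_P)^2]+o_{\mathcal P}(1).\end{aligned}$$
The second equality uses $\mathbb E[w_Pp_P(X-m_P)\mid Z]=0$. Since $w_Pp_P\ge\underline w\,\underline p$, it follows that $n^{-1}\sum_t\|\bar g_t-m_P\|_2^2=o_{\mathcal P}(1)$.

Put $a_t^*=w_P(X_t,Z_t)\{X_t-m_P(Z_t)\}$. Then $n^{-1}\sum_t\mathbb E_{t-1}(a_t-a_t^*)^2$ tends to zero in probability and, being bounded, in mean, uniformly over $\mathcal P$. Therefore $n^{-1/2}\sum_t(a_t-a_t^*)R_t^0=o_{\mathcal P}(1)$, and
$$\hat I=\mathbb E[w_Pp_P(X-m_P)X]+o_{\mathcal P}(1)=I_P+o_{\mathcal P}(1).$$
As $I_P\ge\underline w\,\underline p\,\underline v$, substituting into (9) completes the proof. ∎

## Appendix C: Proof of Theorem 6

### C.1 The upper bound

We need only Lipschitz continuity of the density, so take $\gamma=1$ and $K=\frac12\mathbb 1_{[-1,1]}$. We retain the notation of Appendix B.

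**Step 1: Resolution levels.** Put
$$k_l=2^{ld},\qquad\delta_l=k_l^{-\beta/d},\qquad h_l=(k_l/n)^{1/2},\qquad\eta_l=h_l/\log^2n.$$
Choose $l_0$ with $k_{l_0}\asymp n^{d/(2\beta+d)}$, and $l_1$ with $k_{l_1}\asymp n^\rho$ for a fixed $\rho\in(d/(2\beta),1)$. Sums over $l$ run from $l_0$ to $l_1$. Let $\delta=\delta_{l_0}\asymp h_{l_0}$. Since $\beta>d/2$,
$$\sum_l\delta_lh_l\le C\delta^2,\qquad\delta^2\log^4n+\delta_{l_1}=o(n^{-1/2}),\qquad\sum_l(h_l+\eta_l/h_l)=o(1).\tag{10}$$
The Hölder ball has $H(u)\le Cu^{-d/\beta}$, so Appendix B.3 supplies a pilot satisfying (D1) with $\tilde f\in\mathcal F$. Let $K_t^{(l)}$ be the kernel proxy with bandwidth $h_l$.

Let $V_l$ be the space of piecewise polynomials of degree less than $\beta$ on the dyadic cubes of side $2^{-l}$. Take Lebesgue-orthogonal bases $\mathcal B_{l_0}$ of $V_{l_0}$ and $\mathcal B_l$ of $V_l\ominus V_{l-1}$, formed by rescaling fixed bases on the unit cube (Alpert, 1993). Normalise them so that $\int\phi^2=1/k_l$ for $\phi\in\mathcal B_l$. Then $|\mathcal B_l|\le Ck_l$ and $\sum_{\phi\in\mathcal B_l}|\phi|\le C$, and $\mathbb E|\phi|+\mathbb E\phi^2\le C/k_l$ for each such $\phi$. If $g=\sum_\phi b_\phi\phi$, then $b_\phi=k_l\int g\phi$, so
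$$\sum_{\phi\in\mathcal B_l}|b_\phi|\le Ck_l\|g\|_1\qquad\text{for each }l.\tag{11}$$

**Step 2: The estimator.** Divide the main sample into $B=\lceil\log n\rceil$ blocks of size $N=\lfloor n/B\rfloor$, discarding the remainder. In each block, start from $T_{\phi,0}=0$ and set, for $\phi\in\mathcal B_l$,
$$g_t=\sum_l\sum_{\phi\in\mathcal B_l}\sinh(\eta_lT_{\phi,t-1})\,\phi,\qquad a_t=\operatorname{sgn}\{X_t-g_t(Z_t)\},\qquad T_{\phi,t}=T_{\phi,t-1}+a_tK_t^{(l)}\phi(Z_t).$$
Define $\hat I$ and $\hat\theta$ as in Algorithm 1, summing over all blocks, with $K_t^{(l_0)}$ in place of $K_t$ and $NB\sim n$ in place of $n$.

**Step 3: Balance.** Within a block, let $\Psi_t=\sum_l\sum_{\phi\in\mathcal B_l}\cosh(\eta_lT_{\phi,t})/\eta_l$. For $|y|\le1$ we have $\cosh(x+y)\le\cosh x+y\sinh x+y^2\cosh x$. For large $n$, (6) therefore gives
$$\mathbb E_{t-1}\Psi_t-\Psi_{t-1}\le\mathbb E_{t-1}[a_t\tilde pg_t]+C\sum_l\Big(h_l+\frac{\eta_l}{h_l}\Big)\frac1{k_l}\sum_{\phi\in\mathcal B_l}\cosh(\eta_lT_{\phi,t-1}).$$
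By $\cosh\le1+|\sinh|$, (10) and (11), the last term is $o(1)(1+\|g_t\|_1)$.

Next, $a_t\tilde pg_t=a_t\tilde pX_t-\tilde p|X_t-g_t|$, and by (M1),
$$\mathbb E_{t-1}|X_t-g_t|\ge\max\{\underline v/2,\ \|g_t\|_1-1\}\ge c(1+\|g_t\|_1).$$
Hence, for large $n$,
$$\mathbb E_{t-1}\Psi_t-\Psi_{t-1}\le\mathbb E_{t-1}[a_t\tilde pX_t]-c.$$
Now $\Psi_0\le C\sqrt{nk_{l_1}}\log^2n=o(N)$ and $\Psi_N\ge0$. Summing over the block gives
$$\mathbb E\Big[\frac1N\sum_{t\le N}a_t\tilde pX_t\Big]\ge\frac c2,\qquad\mathbb E\Psi_N\le Cn.$$

The block averages on the left are independent and bounded, and $B\to\infty$. Chebyshev's inequality and (6) thus give $\hat I\ge c/2-o_{\mathcal P}(1)$. Moreover $e^{\eta_l|T_{\phi,N}|}\le2\Psi_N$, so Jensen's inequality gives $\mathbb E|T_{\phi,N}|\le C\log n/\eta_l$.

**Step 4: Expansion.** Write $\Delta=\sum_l\Delta_l+r$, where $\Delta_l=\sum_{\phi\in\mathcal B_l}b_\phi\phi$ is the Lebesgue projection onto level $l$. The $\beta$-Hölder norm of $\Delta$ is at most two. Local polynomial approximation therefore gives $\|\Delta_l\|_\infty\le C\delta_l$ for $l>l_0$, and $\|r\|_\infty\le C\delta_{l_1}$. By (D1), $\|\Delta_{l_0}\|_2=O_{\mathcal P}(\delta)$. Put
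$$\zeta_t=R_t-R_t^0-(\theta_P-\tilde\theta)K_t^{(l_0)}X_t-\sum_lK_t^{(l)}\Delta_l(Z_t).$$
As in (8),
$$\hat I(\hat\theta-\theta_P)=\frac1{NB}\sum_ta_t(R_t^0+\zeta_t)+\frac1{NB}\sum_{\text{blocks}}\sum_\phi b_\phi T_{\phi,N}.$$
By (6), (7) and (10),
$$\big\|\mathbb E[\zeta_t\mid X,Z]\big\|_1=O_{\mathcal P}\Big(\delta^2+\sum_l\delta_lh_l+\delta_{l_1}\Big)=o_{\mathcal P}(n^{-1/2}),$$
$$\|\zeta_t\|_2=O_{\mathcal P}\Big(\sqrt\delta+\sum_l\delta_l/\sqrt{h_l}\Big)=o_{\mathcal P}(1).$$
By (11) and Step 3, the last term of the expansion is
$$O_{\mathcal P}\Big(\frac{\log n}N\sum_l\frac{k_l\delta_l}{\eta_l}\Big)=O_{\mathcal P}\Big(\log^4n\sum_l\delta_lh_l\Big)=o_{\mathcal P}(n^{-1/2}).$$
Since $a_t^2=1$, the martingale central limit theorem gives (3). ∎

### C.2 The lower bound

We use $F_0$, $J$, $\chi$ and $p_0$ from Appendix A. Let $Z$ be uniform, and divide $[0,1]^d$ into $k=\lceil n^{2/(2\beta+d)}\rceil^d$ equal cubes. Call the concentric subcube with half the volume the *core* of each cube. Let $X$ be a uniform sign when $Z$ lies in a core, and zero otherwise. This fixes the design, and $\mathbb E\operatorname{Var}(X\mid Z)=1/2$.

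On cube $j$, let $\psi_j$ be a rescaled copy of a fixed smooth bump with values in $[0,1]$, equal to one on the core and zero near the boundary. For independent uniform signs $\sigma_j$, put $U(z)=\sum_j\sigma_j\psi_j(z)$. With small constants $\epsilon$ and $c_0$, set
$$\lambda=c_0k^{-\beta/d},\qquad\theta_1=-\epsilon\lambda/p_0,\qquad q=\theta_1x+\lambda U,\qquad\xi=-(p_0+\epsilon xU)\,q.$$
Consider the two conditional distribution functions
$$F_0(y)+\epsilon xUJ(y)\qquad\text{and}\qquad F_0(y)+\epsilon xUJ(y)+\xi\chi(y).$$
Both satisfy (M3). Since $|q|\le1/2$, their $\tau$th quantiles are $0$ and $q$ respectively. Also $\lambda U\in\mathcal F$ for small $c_0$. The two families therefore lie in $\mathcal P$, with parameters $0$ and $\theta_1$.

Averaged over the signs, $\xi$ equals $-x(p_0\theta_1+\epsilon\lambda U^2)$. This vanishes everywhere, because $U^2=1$ on the cores and $x=0$ elsewhere.

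Condition on all the covariates. The responses in different cubes are then independent under each mixture. In a cube containing at most one observation, the two mixtures coincide. In a cube containing $N_j\ge2$ observations, their squared Hellinger distance is at most $CN_j\lambda^2$, by convexity, subadditivity and $|\xi|\le C\lambda$. The squared Hellinger distance between the full mixtures is thus at most
$$C\lambda^2\,\mathbb E\sum_jN_j(N_j-1)\le C\lambda^2n^2/k\le Cc_0^2.$$
For small $c_0$, the total variation distance is at most $\alpha$. Since $|\theta_1|\asymp n^{-2\beta/(2\beta+d)}$, Le Cam's argument completes the proof. ∎
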